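# Dimension estimates for projections of invariant measures, and quantum limits on hyperbolic three-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider ergodic measures for the geodesic flow of a closed hyperbolic 3-manifold, and their projections to the manifold. We prove that the projection has the largest possible dimension, unless the geodesics are confined to a zero-dimensional family of totally geodesic planes. It follows that a quantum limit cannot be carried by a set of dimension less than 3, unless it is a combination of area measures of closed totally geodesic surfaces.

## 1 Introduction

Let $M$ be a closed Riemannian manifold, let $\pi\colon SM\to M$ be its unit tangent bundle, and let $\mu$ be a probability measure on $SM$ that is invariant under the geodesic flow. We write $\dim\nu=d$ if a measure $\nu$ is carried by a Borel set of Hausdorff dimension $d$ and vanishes on all Borel sets of smaller dimension. The projection problem asks when $\dim\pi_*\mu$ takes its largest possible value, $\min\{\dim M,\dim\mu\}$. Ledrappier and Lindenstrauss [LL] proved that it always does when $M$ is a surface. Järvenpää, Järvenpää and Leikas [JJL] showed that it need not when $\dim M\ge 3$. To our knowledge it has remained open which measures lose dimension, even for hyperbolic 3-manifolds. See [HJJL, Li] for later work on the problem.

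We answer this question for ergodic measures on hyperbolic 3-manifolds. From now on $M=\Gamma\backslash\mathbb H^3$ is closed and oriented, with curvature $-1$. An ergodic measure has entropy $h\in[0,2]$ and dimension $1+2h$.

**Definition 1.1.** An ergodic measure $\mu$ is *planar* if there is a set $\mathcal P$ of totally geodesic planes in $\mathbb H^3$, of Hausdorff dimension 0 in the manifold of all planes, such that $\mu$-almost every geodesic has a lift contained in a plane from $\mathcal P$.

The basic example is the Liouville measure of a closed immersed totally geodesic surface, which we call a *surface measure*. It has entropy 1 and dimension 3, and its projection has dimension 2.

**Theorem 1.2.** *Let $\mu$ be an ergodic probability measure for the geodesic flow of $M$. Then*
$$
\dim\pi_*\mu=\begin{cases}\min\{2,\dim\mu\}&\text{if $\mu$ is planar},\\ \min\{3,\dim\mu\}&\text{otherwise.}\end{cases}
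$$

One motivation for the problem comes from eigenfunctions. A *quantum limit* is a weak limit of measures $|\psi_j|^2\,d\mathrm{vol}$, where the $\psi_j$ are $L^2$-normalized Laplace eigenfunctions whose eigenvalues tend to infinity.

**Theorem 1.3.** *Every quantum limit $\nu$ on $M$ satisfies one of the following.*

*(A) There is a non-zero measure $\nu'\le\nu$ that vanishes on all Borel sets of dimension less than 3.*

*(B) $\nu$ is a countable convex combination of normalized area measures of closed immersed totally geodesic surfaces.*

Many hyperbolic 3-manifolds contain no such surface (see [MR]), and for these (A) always holds. We do not exclude (B) when surfaces are present. We also do not prove that $\pi_*\mu$ is absolutely continuous when $\dim\mu>3$.

### 1.1 Unions of geodesics, and non-clustering

Geodesics are straight lines in the Klein model, so Theorem 1.2 concerns unions of lines in $\mathbb R^3$. Wang and Zahl [WZ] showed that tubes in $\mathbb R^3$ can overlap heavily only by clustering inside convex sets. We use the formulation in [GWZ, Theorem 1.1]. A $\delta$-tube is the $\delta$-neighbourhood of a unit segment.

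**Theorem 1.4 (Wang–Zahl).** *For every $\varepsilon>0$ there is $\eta>0$ such that the following holds for small $\delta$. Let $\mathbb T$ be a set of $\delta$-tubes in the unit ball of $\mathbb R^3$, with $\sum_{T\subset W}|T|\le\delta^{-\eta}|W|$ for every convex set $W$. If $Y(T)\subset T$ and $|Y(T)|\ge\delta^\eta|T|$ for each $T$, then $|\bigcup_T Y(T)|\ge\delta^\varepsilon\sum_T|T|$.*

Our task is to verify the non-clustering hypothesis. Proposition 6.1 does this. If $\mu$ is not planar, then the $\mu$-generic geodesics in an $a\times b\times 1$ prism have mass at most about $(ab)^h$.

### 1.2 From Theorem 1.2 to quantum limits

The following is proved in Section 7.

**Proposition 1.5.** *A planar ergodic measure with entropy at least 1 is a surface measure.*

*Proof of Theorem 1.3.* After passing to a subsequence, $\nu=\pi_*\mu$ for a semiclassical measure $\mu$. Such a measure is flow-invariant, and Anantharaman and Nonnenmacher [AN] proved that its entropy is at least $(\dim M-1)/2=1$. Thus the entropies of its ergodic components have average at least 1.

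Consider the components that have entropy at least 1 and are not surface measures. By Proposition 1.5 and Theorem 1.2, their projections have dimension 3. If they have positive total weight, we obtain (A).

Otherwise almost every component has entropy at most 1, and hence exactly 1. Almost every component is then a surface measure. There are only countably many of these, so we obtain (B). ∎

### 1.3 Proof philosophy, and previous work

Consider an arbitrary invariant set $E\subset SM$. The bounds that use only $\dim E$ say that $\dim\pi(E)$ is at least $\min\{2,\dim E\}$ and at least $\min\{3,\dim E-1\}$. See Zahl [Za] for lines and Li [Li] for geodesics. These leave open the range $2<\dim E<4$. The entropy bound of [AN] falls in the middle of that range, where they give only dimension 2. In a different direction, Kim and Miller [KM] showed that the *support* of a semiclassical measure contains the unit tangent bundle of a closed totally geodesic submanifold.

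Pham, Shen and Tran [PST] applied Theorem 1.4 to rotated difference sets in the plane. There the lines carry a product measure, and the prism estimate follows directly from this. Here the two endpoints of a geodesic are almost independent, but that is not enough, as surface measures show.

The new point is a rigidity statement, Proposition 5.3. Unless the endpoints lie on circles, a circle captures at most half of their dimension. For Patterson–Sullivan measures, sharper information of this type follows from the work of Dufloux [Du]. Our measures are only assumed to be ergodic.

Several ingredients are borrowed:

- Section 6 adapts Misiurewicz's proof of the variational principle [Mi] and the local entropy averages of Hochman and Shmerkin [HS].
- The last step of Section 5 is an entropy form of the classical count of pairs of curves through a point.
- Lemma 4.2 is a decay estimate in the spirit of [KLW].
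- Random sampling is used as in [GWZ, PST] to pass from a measure on lines to a set of tubes.

## 2 A sketch of the proof

This section is informal. A geodesic has a forward endpoint $u$ and a backward endpoint $s$ on the sphere. At scale $\delta$ each takes about $\delta^{-h}$ values, and they are almost independent. A thin slab meets the sphere in a neighbourhood of a circle. We would like to show that at most $\delta^{-h/2}$ values of $u$ lie near any one circle.

A single rich circle contradicts no incidence estimate. However, if we push it forward by the flow and average, we obtain an invariant measure on the frame bundle. This attaches a random rich circle to *every* typical geodesic.

Now take two of these circles through the same endpoint $u$. If they cross transversely, then together they determine $u$. Each therefore holds at least half of the information in $u$, and so cannot be rich.

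If instead they are tangent, then the direction of the circle at $u$ depends only on $u$. The directions of a circle at $u$ and at $s$ are related by a reflection. Comparing this relation for two independent values of $s$ forces $u$ onto one fixed circle. That can only happen in the planar case.

## 3 Notation

We fix an ergodic measure $\mu$, of entropy $h$, for the geodesic flow $\phi_t$. Implicit constants may depend on $M$, $\mu$ and other fixed choices, but never on a scale.

### 3.1 Frames, endpoints, and circles

We use the hyperboloid model in $\mathbb R^{1,3}$, with $\langle v,w\rangle=-v_0w_0+v_1w_1+v_2w_2+v_3w_3$. A *frame* is a positively oriented orthonormal basis $(e_0,e_1,e_2,e_3)$ with $e_0\in\mathbb H^3$. Let $X$ be the space of frames modulo $\Gamma$. Forgetting $e_2,e_3$ makes $X$ a circle bundle over $SM$.

The flow multiplies $e_0\pm e_1$ by $e^{\pm t}$ and fixes $e_2,e_3$. A *lift* of $\mu$ is a flow-invariant probability measure on $X$ that projects to $\mu$.

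The *unstable leaf* of a frame is its orbit under the unipotent isometries fixing $e_0-e_1$. These change $e_2$ and $e_3$ by multiples of $e_0-e_1$. Each leaf is a Euclidean plane, $\phi_t$ dilates it by $e^t$, and it projects isometrically to an unstable leaf of the geodesic flow. Stable leaves are defined using $e_0+e_1$.

Partition $M$ into finitely many small Borel sets with $\pi_*\mu$-null boundaries, and lift each one to $\mathbb H^3$. This gives a bounded fundamental domain $D$. We represent each $x\in X$ by the frame with $e_0\in D$, and define $u,s\in S^2$ and $N\in\mathbb R\times\mathbb R^3$ by
$$
e_0+e_1\parallel(1,u),\qquad e_0-e_1\parallel(1,s),\qquad N=(N_0,n)=e_3 .
$$
The endpoints $u,s$ depend only on the image of $x$ in $SM$. The vector $N$ is bounded, and $|u-s|\ge c_0$ for some $c_0>0$.

The plane $N^\perp\cap\mathbb H^3$ contains the geodesic. Its boundary is the circle $\{w\in S^2: n\cdot w=N_0\}$. The disc $\{n\cdot w>N_0\}$ has inner unit normals $\alpha=n-N_0u$ at $u$ and $\beta=n-N_0s$ at $s$. Put $\hat u=(u,\alpha)$ and $\hat s=(s,\beta)$. Reflection in $(u-s)^\perp$ preserves the disc and exchanges $u$ and $s$, so
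$$
\alpha=R(u,\hat s),\qquad\text{where } R(u,\hat s)\text{ is the reflection of $\beta$ in }(u-s)^\perp. \tag{3.1}
$$

An *unstable plaque* is the set of frames based in $D$ that lie on one unstable leaf of the universal cover. On such a plaque $\hat s$ is constant. The function $u$ is a similarity followed by inverse stereographic projection from $s$. In particular $u$ is bi-Lipschitz on the plaque, and straight lines in the leaf correspond to circles through $s$.

Let $\eta^+$ be the partition into unstable plaques, and $\eta^-$ the partition into stable plaques. We use the same terms in $SM$.

### 3.2 Results from ergodic theory

A measure has *exact dimension* $d$ if its local dimension exists and equals $d$ almost everywhere.

**Theorem 3.1.**

*(A) [BK, Ka] The $\Gamma$-invariant lift of $\mu$ to $S\mathbb H^3$ is $m\times dt$, where $m$ is a Radon measure on pairs of distinct endpoints. The measure $m$ has exact dimension $2h$.*

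*(B) [LY, EL] The conditional measures of $\mu$, and of every lift of $\mu$, on stable and unstable plaques have exact dimension $h$. If $h=0$ they are point masses.*

*(C) [LS, LY] There is $\tau>0$ such that all positive powers of $f=\phi_\tau$ are ergodic, together with a measurable partition $\xi$ of $SM$ with the following properties. Its atoms are subsets of unstable leaves, of diameter at most 1. The partition $f^{-1}\xi$ refines $\xi$. For almost every $x$, the atoms of $f^j\xi$ containing $x$ increase to the leaf of $x$.*

*(D) Let $V$ be the one-parameter group of unstable changes of frame that fix $e_3$. Suppose a flow-invariant probability measure on $X$ has conditional measures of exact dimension 1 along $V$-orbits. Then it is $V$-invariant [EL, §7]. It is therefore invariant under the group $SO_0(2,1)$ of changes of frame fixing $e_3$ [Mo]. Hence it is a convex combination of the Haar measure on $X$ and Haar measures on closed orbits of this group [Ra].*

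In (B) we use that $X\to SM$ is an isometric extension, so that every ergodic component of a lift has entropy $h$.

The conditional measures for the partitions $f^j\xi$ fit together into a Radon measure $\mu_x^u$ on the unstable leaf of $x$. It is defined up to scalars, depends only on the leaf, and is equivariant under the flow.

**Definition 3.2.** The measure $\mu$ is *collinear* if $\mu^u_x$ is carried by a straight line for almost every $x$.

By Theorem 3.1(B), collinear measures have $h\le1$, and non-collinear measures have $h>0$.

### 3.3 Entropy

We write $H$ for Shannon entropy and $I$ for mutual information. If $Z$ is a bounded random vector, $[Z]_q$ denotes the cube containing $Z$ in a grid of side $e^{-q}$. Translating the grid changes entropies by $O(1)$. If the law of $Z$ has exact dimension $d$, then $H([Z]_q)=dq+o(q)$.

If $Z_1,\dots,Z_k$ are conditionally independent given $Z$, then
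$$
I(Z;Z_1,\dots,Z_k)\le\sum_i I(Z;Z_i). \tag{3.2}
$$

**Lemma 3.3.** *For every lift of $\mu$, both $H([u]_q)$ and $H([s]_q)$ equal $hq+o(q)$. Moreover,*
$$
I([u]_q;\eta^+)=o(q),\qquad I([s]_q;\eta^-)=o(q).
$$

*Proof.* The law of $(u,s)$ is absolutely continuous with respect to $m$, so $H([u]_q,[s]_q)=2hq+o(q)$. By Theorem 3.1(B) and bounded convergence, both $H([u]_q\mid\eta^+)$ and $H([s]_q\mid\eta^-)$ equal $hq+o(q)$.

Since $u$ is constant on stable plaques, $H([s]_q\mid[u]_q)\ge hq-o(q)$. Hence $H([u]_q)\le hq+o(q)$. This gives both claims about $u$, and the claims about $s$ are symmetric. ∎

## 4 Measures whose endpoints lie on circles

We first describe collinear measures. We then show that all other measures give polynomially small mass to neighbourhoods of circles.

**Proposition 4.1.** *If $\mu$ is collinear, then it is planar. If in addition $h=1$, then it is a surface measure.*

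*Proof.* If $h=0$, then $m$ is carried by a set of dimension 0. Choosing a plane through each geodesic, smoothly on each of countably many charts, shows that $\mu$ is planar. From now on suppose $h>0$.

**Step 1.** The measures $\mu_x^u$ have no atoms. So for almost every $x$, the line carrying $\mu_x^u$ is unique and passes through $x$. It determines a circle through $u$ and $s$, and hence a plane containing the geodesic.

Choose $e_3$ to be either unit normal of this plane, with equal probability. By equivariance, this defines a lift $\tilde\mu$. Off a null set, the plane is constant on unstable plaques. So is its normal $N$, because $\beta$ fixes the sign. Lemma 3.3 therefore gives
$$
I([u]_q;[N]_q)=o(q). \tag{4.1}
$$

**Step 2.** Let $\delta=e^{-q}$, and fix a small $\kappa>0$. Let $u_1,u_2,u_3$ be copies of $u$ that are conditionally independent given $[N]_q$.

The conditional law of $u$ given $[N]_q$ is an average of its laws on plaques. The probability that $|u_1-u_2|\le\delta^\kappa$ is thus at most the expected value, over plaques, of the largest mass of a $\delta^\kappa$-ball. This tends to 0, since the laws on plaques have no atoms.

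If the three points are $\delta^\kappa$-separated on the sphere, they span a triangle of area $\gtrsim\delta^{3\kappa}$. The relations $\langle N,(1,u_i)\rangle=O(\delta)$ and $\langle N,N\rangle=1$ then determine $\pm N$ up to an error $O(\delta^{1-3\kappa})$. Consequently
$$
H\big([N]_q\mid[u_1]_q,[u_2]_q,[u_3]_q\big)\le12\kappa q+o(q).
$$
By (3.2) and (4.1), $H([N]_q)\le12\kappa q+o(q)$. Since $\kappa$ is arbitrary, $H([N]_q)=o(q)$.

By Fatou's lemma, for every $\varepsilon>0$ the cube $[N]_q$ almost surely has probability at least $e^{-\varepsilon q}$ for infinitely many integers $q$. There are at most $e^{\varepsilon q}$ such cubes for each $q$. Hence the law of $N$ is carried by a set of dimension 0, and $\mu$ is planar.

**Step 3.** Suppose $h=1$. The unstable conditional measures of $\tilde\mu$ are carried by $V$-orbits and have dimension 1, so Theorem 3.1(D) applies. Since $\mu$ is ergodic, each measure in the resulting combination projects to $\mu$. The Haar measure on $X$ does not occur, because its entropy is 2. The Haar measure on a closed $SO_0(2,1)$-orbit projects to a surface measure. ∎

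**Lemma 4.2.** *Suppose $\mu$ is not collinear, and let $p>0$. There is a set $\Omega'\subset SM$ with $\mu(\Omega')\ge1-p$, and a number $c>0$, such that*
$$
\mu\{x\in\Omega':|s-w|\le r\}\lesssim r^c,\qquad \mu\{x\in\Omega':\operatorname{dist}(u,\Sigma)\le r\}\lesssim r^c
$$
*for all $r\in(0,1)$, all $w\in S^2$, and all circles $\Sigma$ of diameter at least $c_0/4$.*

*Proof.* For the first bound, apply Egorov's theorem to the local dimension $h>0$ of the stable conditional measures, and integrate over stable plaques. We turn to the second bound.

**Step 1.** Let $\mu_x^\xi$ be the conditional measures for $\xi$. If almost all of them were carried by lines, the same would hold for each $f^j\xi$, and $\mu$ would be collinear.

The lines meeting a closed ball form a compact set. Hence there are $r_0,c_1\in(0,1)$ and a set $Y$ of positive measure, which is a union of atoms of $\xi$, such that for $x\in Y$ the $r_0$-neighbourhood of every line has $\mu_x^\xi$-measure at most $1-c_1$. Replacing $f$ by a power, we may assume $2e^{-\tau}\le r_0$.

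By the ergodic theorem, we can choose $\Omega'$ so that
$$
\#\{0\le j<J:f^jx\in Y\}\ge\mu(Y)J/2-O(1)\qquad\text{for all }x\in\Omega'\text{ and all }J. \tag{4.2}
$$

**Step 2.** Fix an atom of $\xi$, and work with its conditional measure. The atom meets $O(1)$ plaques. So within it, $\{\operatorname{dist}(u,\Sigma)\le r\}$ is covered by $O(1)$ sets $Z$, each the $O(r)$-neighbourhood of a line or of a circle of radius $\gtrsim1$. Fix one such $Z$.

Let $\xi_j=f^{-j}\xi$, and let $E_j$ be the union of the atoms of $\xi_j$ that give $Z$ positive conditional measure. Up to null sets, $Z\subset E_{j+1}\subset E_j$.

If $A$ is an atom of $\xi_j$, then $f^j(A\cap Z)$ lies within $O(re^{j\tau}+e^{-j\tau})$ of a line. This distance is at most $e^{-\tau}$ for $j_0\le j<J$, where $j_0=O(1)$ and $J=\tau^{-1}\log(1/r)-O(1)$. For these $j$, the set $f^j(A\cap E_{j+1})$ lies within $2e^{-\tau}$ of that line. Thus
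$$
\mu(E_{j+1}\mid\xi_j)(x)\le1-c_1\qquad\text{whenever }f^jx\in Y.
$$

The event $f^jx\in Y$ is $\xi_j$-measurable. It follows that
$$
\mathbf 1_{E_j}(x)\,(1-c_1)^{-\#\{j_0\le i<j\,:\,f^ix\in Y\}},\qquad j_0\le j\le J,
$$
is a supermartingale. By (4.2), the conditional measure of $Z\cap\Omega'$ is $\lesssim(1-c_1)^{\mu(Y)J/2}\lesssim r^c$. Integrating over the atoms of $\xi$ finishes the proof. ∎

## 5 A circle captures at most half of the dimension

In this section $\mu$ is not collinear. Probabilities and entropies refer to an arbitrary fixed lift of $\mu$, and $\delta=e^{-q}$.

### 5.1 Tangent vs transverse circles

**Lemma 5.1.**

*(A) Let $\hat s,\hat s'$ be unit tangent vectors to $S^2$ at distinct points $s,s'$. There is a circle $\Sigma$ through $s$ with the following property. If $|u-s|\ge c_0/2$, $u\ne s'$, and $|R(u,\hat s)-R(u,\hat s')|\le r$, then $\operatorname{dist}(u,\Sigma)\lesssim r/|s-s'|$.*

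*(B) Let $(N_0,n)$ and $(N_0',n')$ be bounded, and let $\theta\in(0,1]$. The points $u\in S^2$ with*
$$
|n\cdot u-N_0|\lesssim\delta,\qquad|n'\cdot u-N_0'|\lesssim\delta,\qquad|\det(n,n',u)|\gtrsim\theta
$$
*lie in two balls of radius $O(\delta/\theta^2)$.*

*Proof.* (A) Consider the disc whose boundary passes through $u$ and $s$, with inner normal $\hat s$ at $s$. Its inner normal at $u$ is $R(u,\hat s)$.

Project stereographically from $s$, which preserves angles. Let $z,z'\in\mathbb C$ be the images of $u,s'$. Then $|z|\lesssim1$ and $|z'|\lesssim1/|s-s'|$.

The discs associated to $\hat s$ become half-planes, all with the same inner normal. The discs associated to $\hat s'$ have a common inner normal $e^{i\vartheta}$ at $z'$. By reflection, the one passing through $z$ has inner normal $-e^{i(2\arg(z-z')-\vartheta)}$ there.

The hypothesis therefore determines $\arg(z-z')$ modulo $\pi$, up to $O(r)$. So $z$ lies within $O(r|z-z'|)$ of a fixed line through $z'$. Let $\Sigma$ be the corresponding circle.

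(B) Let $e$ be the unit vector in the direction $n\times n'$. We have $|n\times n'|\gtrsim\theta$ and $|e\cdot u|\gtrsim\theta$. The two linear conditions determine the component of $u$ orthogonal to $e$ up to $O(\delta/\theta)$. Since $|u|=1$, they determine $(e\cdot u)^2$ up to $O(\delta/\theta)$, and hence $|e\cdot u|$ up to $O(\delta/\theta^2)$. ∎

### 5.2 An endpoint does not determine the direction of the circle

**Lemma 5.2.** *Fix $\kappa\in(0,1/4)$. As $q\to\infty$,*
$$
\sup_g\mathbb P\big(|\alpha-g([u]_q)|\le\delta^\kappa\big)\to0,\qquad\sup_g\mathbb P\big(|\beta-g([s]_q)|\le\delta^\kappa\big)\to0,
$$
*where $g$ ranges over all functions with values in $\mathbb R^3$.*

*Proof.* **Step 1.** Suppose that, along a sequence of $q$, one of the two events has probability at least $2p>0$ for a suitable $g$. In the first case put $(Z_1,Z_2)=([u]_q,[\hat s]_q)$. In the second put $(Z_1,Z_2)=([\hat u]_q,[s]_q)$.

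Recall that $\hat s$ is constant on unstable plaques and $\hat u$ is constant on stable plaques. By Lemma 3.3, $I(Z_1;Z_2)=o(q)$ in both cases.

Intersect the event with the preimage of the set $\Omega'$ from Lemma 4.2. Let $\mathbb P'$ be the law conditioned on this intersection, and let $I'$ denote mutual information under $\mathbb P'$. Then
$$
I'(Z_1;Z_2)\le p^{-1}\big(I(Z_1;Z_2)+\log2\big)=o(q).
$$
Under $\mathbb P'$, in both cases, $Z_1$ determines $\hat u$ and $Z_2$ determines $\hat s$, each up to an error $O(\delta^\kappa)$.

**Step 2.** Let $x,y,y'$ be independent with law $\mathbb P'$. Say that $x$ *matches* $y$ if $(Z_1(x),Z_2(y))$ is a value that $(Z_1,Z_2)$ takes with positive $\mathbb P'$-probability. By Jensen's inequality, the probability of a match is
$$
\sum_{\mathbb P'(z_1,z_2)>0}\mathbb P'(z_1)\,\mathbb P'(z_2)\ \ge\ e^{-I'(Z_1;Z_2)}=\delta^{o(1)}.
$$

If $x$ matches $y$, then there is a single frame whose $\hat u$ is within $O(\delta^\kappa)$ of $\hat u(x)$, and whose $\hat s$ is within $O(\delta^\kappa)$ of $\hat s(y)$. Applying (3.1) to that frame gives
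$$
|u(x)-s(y)|\ge c_0/2,\qquad\alpha(x)=R\big(u(x),\hat s(y)\big)+O(\delta^\kappa). \tag{5.1}
$$

**Step 3.** By Cauchy–Schwarz, $x$ matches both $y$ and $y'$ with probability at least $\delta^{o(1)}$. By Lemma 4.2, the probability that $|s(y)-s(y')|\le\delta^{\kappa/2}$ is $O(\delta^{c\kappa/2})$. We can therefore fix $y,y'$ with $|s(y)-s(y')|>\delta^{\kappa/2}$ such that $x$ matches both with probability at least $\delta^{o(1)}$.

For these $x$, (5.1) and Lemma 5.1(A) place $u(x)$ within $O(\delta^{\kappa/2})$ of one circle through $s(y)$. By the first part of (5.1), this circle has diameter at least $c_0/4$. Lemma 4.2 says that such $x$ have probability $O(\delta^{c\kappa/2})$, which is a contradiction. ∎

### 5.3 The entropy estimate

**Proposition 5.3.** *If $\mu$ is not collinear, then every lift of $\mu$ satisfies*
$$
H([u]_q\mid[N]_q)\le\tfrac12hq+o(q),\qquad H([s]_q\mid[N]_q)\le\tfrac12hq+o(q).
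$$

*Proof.* We prove the first bound. The second follows in the same way from the second half of Lemma 5.2.

Fix $\kappa\in(0,1/4)$ and write $U=[u]_q$. Take two frames that are conditionally independent given $U$. Use primes for the second frame, and put $C=[N]_q$ and $C'=[N']_q$.

By Lemma 5.2, with probability $1-o(1)$ both $|\alpha-\alpha'|$ and $|\alpha+\alpha'|$ exceed $\delta^\kappa$. Since $u'=u+O(\delta)$, on this event
$$
|\det(n,n',u)|=|\det(\alpha,\alpha',u)|+O(\delta)\gtrsim\delta^\kappa.
$$
Apply Lemma 5.1(B) to the centres of the cubes $C$ and $C'$. On this event, the pair $(C,C')$ leaves $O(\delta^{-4\kappa})$ possibilities for $U$. Hence $H(U\mid C,C')\le4\kappa q+o(q)$.

By (3.2), $H(U)\le2I(U;C)+4\kappa q+o(q)$. Therefore
$$
H(U\mid C)=H(U)-I(U;C)\le\tfrac12H(U)+2\kappa q+o(q).
$$
Now use Lemma 3.3 and let $\kappa\to0$. ∎

## 6 Generic geodesics do not cluster into planks

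Call a compact set $\Omega\subset SM$ *uniform* if $u,s$ are continuous on $\Omega$, and the limits
$$
\frac1T\int_0^T\delta_{\phi_{\pm t}x}\,dt\to\mu\quad(T\to\infty),\qquad\frac{\log m\big(B((u,s),r)\big)}{\log r}\to2h\quad(r\to0) \tag{6.1}
$$
hold uniformly for $x\in\Omega$. Here $\delta_y$ is the point mass at $y$, and the first limit is weak. By the theorems of Birkhoff and Egorov, there are uniform sets of measure arbitrarily close to 1. Let $m_\Omega$ be the restriction of $m$ to $\{(u(x),s(x)):x\in\Omega\}$.

For $0<a\le b\le1$, an *$(a,b)$-plank* is a set of pairs $(u,s)$ of the form
$$
|u-u_*|\le b,\quad|s-s_*|\le b,\quad|\langle N_*,(1,u)\rangle|\le a,\quad|\langle N_*,(1,s)\rangle|\le a.
$$
Here $\langle N_*,N_*\rangle=1$, and $|N_*|$ is at most a fixed large constant.

**Proposition 6.1.** *Suppose $\mu$ is not collinear. Let $\Omega$ be uniform and let $\varepsilon>0$. Then every $(a,b)$-plank $P$ satisfies*
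$$
m_\Omega(P)\lesssim_\varepsilon a^{-\varepsilon}(ab)^h.
$$

*Proof.* Write $b=e^{-T_1}$, $a=e^{-T_2}$, and $L=T_2-T_1$. We may assume that $T_2$ is large. We claim that
$$
\#\big\{[u(x)]_{T_2}:x\in\Omega,\ (u(x),s(x))\in P\big\}\le e^{hL/2+\varepsilon T_2}, \tag{6.2}
$$
and that the same holds for $s$.

By (6.1), each pair of cubes has $m_\Omega$-measure $\lesssim a^{2h-\varepsilon}$. So the claim gives $m_\Omega(P)\lesssim(b/a)^ha^{2h-3\varepsilon}$, which is the proposition with $3\varepsilon$ in place of $\varepsilon$. We prove (6.2). For $s$, reverse time and use the second half of Proposition 5.3.

**Step 1.** Suppose (6.2) fails for a sequence of planks with $T_2\to\infty$. Its left side is $O(e^{2L})$, so $L\gtrsim\varepsilon T_2$.

Choose one vector $x\in\Omega$ for each cube counted in (6.2). It satisfies $\langle N_*,e_0\pm e_1\rangle=O(a)$, so it can be completed to a frame with
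$$
|N-N_*|\lesssim e^{-T_2}. \tag{6.3}
$$
Let $F\subset X$ be the set of these frames. Let $\sigma$ be the uniform probability measure on $F$, and put $\sigma_t=(\phi_t)_*\sigma$.

After passing to a subsequence, $L^{-1}\int_{T_1}^{T_2}\sigma_t\,dt$ converges weakly to an invariant measure $\tilde\mu$. Since $L\gtrsim\varepsilon T_2$, (6.1) shows that $\tilde\mu$ is a lift of $\mu$.

**Step 2.** Fix $q\ge1$. Translate the grids of side $e^{-q}$ so that their boundaries are null for the laws of $u$ and $N$ under $\tilde\mu$. Let $\Phi(t)=H_\sigma([u]_t)$. We will show that
$$
\Phi(t+q)-\Phi(t)\le H_{\sigma_t}([u]_q\mid[N]_q)+O(1)\qquad\text{for }T_1\le t\le T_2-q, \tag{6.4}
$$
with an implicit constant independent of $q$.

For $x\in F$, let $\gamma\in\Gamma$ be the element such that the geodesic of $x$ lies in $\gamma D$ at time $t$. Recall that two rays starting in $D$ are $O(1)$ apart at time $t$ if and only if their endpoints are $O(e^{-t})$ apart. Each of the following holds up to $O(1)$ choices.

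(i) The cube $[u(x)]_t$ determines $\gamma$.

(ii) The element $\gamma$ determines $[N(\phi_tx)]_q$. Indeed $N(\phi_tx)=\gamma^{-1}N(x)$, and the matrix $\gamma^{-1}$ has norm $O(e^t)$. By (6.3), $N(\phi_tx)=\gamma^{-1}N_*+O(e^{-q})$.

(iii) Together, $\gamma$ and $[u(\phi_tx)]_q$ determine $[u(x)]_{t+q}$. Indeed, they locate the geodesic at time $t+q$ to within distance $O(1)$.

By (i) and (iii),
$$
\Phi(t+q)-\Phi(t)\le H_\sigma\big([u\circ\phi_t]_q\mid\gamma\big)+O(1).
$$
By (ii), this implies (6.4).

**Step 3.** Integrate (6.4) over $t\in[T_1,T_2-q]$. We have $\Phi(t)=O(q)$ for $t\le T_1+q$, and $\Phi(t)\ge\log\#F-O(q)$ for $t\ge T_2-q$. Conditional entropy is concave in the underlying measure. Hence
$$
q\log\#F-O(q^2)\le L\big(H_{\bar\sigma}([u]_q\mid[N]_q)+O(1)\big),
$$
where $\bar\sigma$ is the average of $\sigma_t$ over $[T_1,T_2-q]$.

Along our sequence $\bar\sigma\to\tilde\mu$. The finitely many cells determined by $[u]_q$ and $[N]_q$ have $\tilde\mu$-null boundaries, by our choice of $D$ and of the grids. Thus
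$$
\limsup\frac{\log\#F}{L}\le\frac{H_{\tilde\mu}([u]_q\mid[N]_q)+O(1)}{q}.
$$
Let $q\to\infty$. By Proposition 5.3, the left side is at most $h/2$. But the failure of (6.2) gives $\log\#F\ge(h/2+\varepsilon)L$, a contradiction. ∎

## 7 Volume estimates and the proof of Theorem 1.2

**Proposition 7.1.** *Let $d=\min\{2,1+2h\}$ if $\mu$ is collinear, and $d=\min\{3,1+2h\}$ otherwise. Then $\pi_*\mu$ vanishes on every Borel set of dimension less than $d$.*

*Proof.* Since $\pi_*\mu$ is an average of arclength measures, the result is clear when $h=0$. Suppose $h>0$, so that $d>1$. Fix a uniform set $\Omega$ and $0<\varepsilon<(d-1)/4$. Let $\eta\le\varepsilon$ be given by Theorem 1.4.

**Step 1.** In the Klein model, the geodesic with endpoints $u,s$ is the chord joining them. The set $D$ lies in a compact subset of the open ball, where the Euclidean and hyperbolic metrics are comparable. Chords meeting $D$ cross the sphere at angles bounded below.

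Shrink the model by a factor of 4. Assign to $(u,s)$ the unit segment $\ell(u,s)$ that contains the chord and has the same midpoint.

We claim that every box $W$ of dimensions $a\times b\times O(1)$, with $\delta\le a\le b\lesssim1$, satisfies
$$
m_\Omega\{\ell\subset W\}\lesssim\delta^{d-3-\varepsilon}ab. \tag{7.1}
$$
This is trivial unless $a$ is small. In that case, consider the chords that meet $D$ and whose segments lie in $W$. Their endpoints lie within $O(a)$ of the central plane of $W$, and this plane passes within $O(a)$ of $D$. Up to orientation, their pairs of endpoints are within $O(b)$ of one another. So these pairs lie in $O(1)$ planks with parameters comparable to $(a,b)$.

If $\mu$ is not collinear, (7.1) follows from Proposition 6.1, because $(ab)^{h-1}\lesssim\delta^{\min\{0,2h-2\}}=\delta^{d-3}$.

If $\mu$ is collinear, we use instead the bound $b^{2h-\varepsilon}$ from (6.1). It suffices because $b^{2h-1}/a\lesssim\delta^{\min\{-1,2h-2\}}=\delta^{d-3}$.

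**Step 2.** Let $\delta$ be small, and let $E$ be a union of at most $\delta^{-d+4\varepsilon}$ balls of radius $\delta$. We claim that
$$
\int\operatorname{length}(\ell\cap E)\,dm_\Omega\le\delta^{\eta/2}. \tag{7.2}
$$

Suppose not. Then there is a set $\mathcal L$ with $m_\Omega(\mathcal L)\gtrsim\delta^{\eta/2}$, each of whose segments meets $E$ in length $\gtrsim\delta^{\eta/2}$. Take a Poisson sample from $\mathcal L$ with intensity $\delta^{1-d+\varepsilon}m_\Omega$, and let $\mathbb T$ consist of the $\delta$-tubes around the sampled segments. These are almost surely distinct, since $m_\Omega$ has no atoms. With probability $1-o(1)$,
$$
\#\mathbb T\ge\delta^{1-d+2\varepsilon}.
$$

By John's theorem, there is a list of $\delta^{-O(1)}$ boxes such that every convex subset of the unit ball containing a $\delta$-tube lies in a listed box of comparable volume. By (7.1), the number of sampled segments in a listed box $W$ is Poisson with mean $O(|W|\delta^{-2})$. Also $|W|\delta^{-2}\gtrsim1$. Chernoff's inequality and a union bound show that, with probability $1-o(1)$,
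$$
\sum_{T\subset W}|T|\lesssim\log(1/\delta)\,|W|\qquad\text{for every convex set }W.
$$

Fix a sample with both properties. Let $E'$ be the $\delta$-neighbourhood of $E$, and put $Y(T)=T\cap E'$. Then $|Y(T)|\gtrsim\delta^{\eta/2}|T|$. Theorem 1.4 gives
$$
|E'|\ge\delta^\varepsilon\sum_T|T|\gtrsim\delta^{3-d+3\varepsilon}.
$$
On the other hand, $|E'|\lesssim\delta^{3-d+4\varepsilon}$. This contradiction proves (7.2).

**Step 3.** Let $B\subset D$ be a Borel set of dimension less than $d-4\varepsilon$, and identify it with its image in $M$. For every $j_0$ we can cover $B$ by sets $E_j$, $j\ge j_0$, where $E_j$ is a union of at most $2^{j(d-4\varepsilon)}$ balls of radius $2^{-j}$. Theorem 3.1(A) and (7.2) give
$$
\mu(\Omega\cap\pi^{-1}B)\lesssim\int\operatorname{length}(\ell\cap B)\,dm_\Omega\le\sum_{j\ge j_0}2^{-j\eta/2}.
$$
Letting $j_0\to\infty$ shows that the left side is 0. Finally, let $\mu(\Omega)\to1$ and $\varepsilon\to0$. ∎

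*Proof of Theorem 1.2.* Since $\pi$ is Lipschitz, $\pi_*\mu$ is carried by a set of dimension at most $\min\{3,1+2h\}$.

If $\mu$ is not planar, then it is not collinear, by Proposition 4.1. Proposition 7.1 gives the matching lower bound.

If $\mu$ is planar, then $\pi_*\mu$ is carried by the image of a zero-dimensional family of planes, and this image has dimension at most 2. Both cases of Proposition 7.1 give the lower bound $\min\{2,1+2h\}$. ∎

*Proof of Proposition 1.5.* Let $\mu$ be planar with $h\ge1$. Its projection is carried by a set of dimension at most 2, so $\mu$ is collinear by Proposition 7.1. Hence $h=1$, and Proposition 4.1 shows that $\mu$ is a surface measure. ∎
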